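\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper, hmargin=1.3in, vmargin=1.35in]{geometry}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newcommand{\restatedname}{}
\newtheorem*{restated}{\restatedname}
\newenvironment{restate}[1]{\renewcommand{\restatedname}{#1}\begin{restated}}{\end{restated}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
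\newcommand{\acts}{\curvearrowright}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Measurable Holomorphic Functions and Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that the universal cover of a compact K\"ahler manifold carries a non-constant random
  holomorphic function with deck-invariant law if and only if the fundamental group does not have
  Kazhdan's property~(T).  This answers, for every K\"ahler group, the question of Mackey that Weiss
  settled for the complex plane.  We also prove that \(\C^{d}\) and the disk are the only Hermitian
  symmetric spaces of non-positive curvature for which every free probability measure-preserving
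  action is separated by a measurable holomorphic function.  The main step converts the sublevel
  sets of a measurable plurisubharmonic function into an invariant measure on positive
  pluriharmonic functions.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let \(N\) be a connected K\"ahler manifold of complex dimension \(n \ge 1\), and let \(G\) be a
unimodular locally compact second countable group that acts on \(N\) properly and cocompactly by
holomorphic isometries.  We call the pair \((N,G)\) a \emph{K\"ahler geometry}.  The main example is
the universal cover of a compact K\"ahler manifold with its deck group.  Others are \(\C^{d}\) with
its translations and a bounded symmetric domain with its automorphisms.  Write \(\mathcal{O}(N)\)
for the Fr\'echet space of holomorphic functions on \(N\).  A \emph{measurable holomorphic function}
for a probability measure-preserving (p.m.p.) action \(G \acts (X,\mu)\) is a Borel map
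\(x \mapsto F_{x} \in \mathcal{O}(N)\), defined on an invariant set of full measure, such that
\(F_{gx}(gz) = F_{x}(z)\).  It is \emph{non-constant} if almost every \(F_{x}\) is non-constant, and
\emph{separating} if \(x \mapsto F_{x}\) is injective on an invariant set of full measure.
\emph{Measurable plurisubharmonic functions} are defined in the same way.  Some p.m.p.\ action has a
non-constant measurable holomorphic function exactly when the non-constant elements of
\(\mathcal{O}(N)\) carry a \(G\)-invariant probability measure.

Mackey asked whether such a measure exists for \(N = G = \C\).  Weiss~\cite{weiss} showed that it
does, and that in fact every free p.m.p.\ action of \(\C\) has a non-constant measurable entire
function.  Gl\"ucksam and Weiss~\cite{gw} extended this to \(\C^{d}\), and Duckworth and
Slutsky~\cite{ds} showed that the function can be chosen separating.  These constructions, like the
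equivariant Weierstrass theorem of Slutsky, Sodin, and Wennman~\cite{ssw}, use towers of finite
regions, and therefore amenability.  For the unit disk \(\D\), whose automorphism group is not
amenable, Buhovsky obtained an invariant measure from a surface with cusps, and Ivrii and
Kreitner~\cite{ik} determined the slowest growth that such a measure allows.

Our main result answers Mackey's question for all simply connected K\"ahler geometries.  The answer
depends on the group alone.

\begin{restate}{Theorem~\ref{thm:main}}
  For a K\"ahler geometry \((N,G)\) with \(N\) simply connected, the following are equivalent.
  \begin{enumerate}
  \item \(G\) does not have Kazhdan's property \textup{(T)}.
  \item Some p.m.p.\ action of \(G\) has a non-constant measurable holomorphic function.
  \item Some p.m.p.\ action of \(G\) has a non-constant measurable plurisubharmonic function.
  \end{enumerate}
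\end{restate}

A group has \emph{property \textup{(T)}} if each of its unitary representations with almost
invariant vectors has a non-zero invariant vector.  For fundamental groups of compact K\"ahler
manifolds, we thus get a description of this property in terms of scalar holomorphic functions.

\begin{restate}{Corollary~\ref{cor:kahler-groups}}
  The fundamental group of a compact K\"ahler manifold \(M\) has property \textup{(T)} if and only
  if every \(\pi_{1}(M)\)-invariant probability measure on \(\mathcal{O}(\widetilde{M})\) is
  concentrated on the constants.
\end{restate}

No growth or moment condition is imposed, and this is the source of the difficulty.  A non-constant
measurable holomorphic function is never integrable, so Hodge theory does not apply to it.  Nor does
the obstruction come from a shortage of holomorphic functions, since \(\widetilde{M}\) may be a
bounded convex domain.

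The theorems of~\cite{weiss,gw,ds} say more than Mackey asked, because they hold for \emph{every}
free action.  Our second result determines how far this extends among symmetric spaces.  In it,
\(D\) is a bounded symmetric domain, possibly a point, and \(d \ge 0\).

\begin{restate}{Theorem~\ref{thm:classification}}
  Let \(N = \C^{d} \times D\) have positive dimension and let \(G = \C^{d} \times \Aut(D)^{\circ}\).
  The following are equivalent.
  \begin{enumerate}
  \item Every free p.m.p.\ action of \(G\) has a separating measurable holomorphic function.
  \item Every free p.m.p.\ action of \(G\) has a non-constant measurable holomorphic function.
  \item The Poisson action of \(G\) has a non-constant measurable holomorphic function.
  \item \(N = \C^{d}\) or \(N = \D\).
  \end{enumerate}
\end{restate}

The case of \(\C^{d}\) is the theorem of~\cite{ds}.  For the disk we prove an equivariant
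Weierstrass theorem.  All results in this paper are modulo null sets, and we do not address the
Borel question posed in~\cite{ds}.

The obstruction in Theorem~\ref{thm:main}, and the one in Theorem~\ref{thm:classification} for
\(d = 0\), come from a single lemma.  Let \(\mathcal{P}\) be the cone of positive pluriharmonic
functions on \(N\), and fix a point \(o \in N\).  The spectral gap \(\lambda(X)\) is the best
constant in the Poincar\'e inequality for the action, and \(c\) is a cutoff function that plays the
role of a fundamental domain.  Both are defined in Section~\ref{sec:averages}.

\begin{restate}{Lemma~\ref{lem:key}}
  Suppose that a p.m.p.\ action \(G \acts X\) with \(\lambda = \lambda(X) > 0\) has a non-constant
  measurable plurisubharmonic function.  Then there is a \(G\)-invariant Borel measure \(\nu\) on
  \(\mathcal{P}\) such that \(\nu\{f : f(o) > t\} \le C/t\) for some \(C\) and all \(t > 0\), and
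  \[
    \int_{\mathcal{P}} \int_{N} c\, b(f) \abs{\nabla f}^{2}\, d\nu(f) = \int_{0}^{\infty} b,
    \qquad
    \lambda \int_{\mathcal{P}} \int_{N} c\, \psi(f)^{2}\, d\nu(f) \le \int_{0}^{\infty} (\psi')^{2}
  \]
  for all non-negative \(b \in C_{c}(0,\infty)\) and all \(\psi \in C^{1}_{c}(0,\infty)\).
\end{restate}

To construct \(\nu\), we discard the given function and keep only its sublevel sets.  The mean exit
time of Brownian motion from such a set has Laplacian \(-1\), and pseudoconvexity turns this into an
\(L^{2}\) bound for its whole complex Hessian.  The spectral gap lets us center these functions and
pass to a limit as the level grows.  Where the limit is very large its Hessian is negligible, and
rescaling leaves a positive pluriharmonic function.  On the modular surface, one should think of the
function \(-\log(y\abs{\eta}^{4})\) from Kronecker's limit formula, which rescales to the height
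\(y\) in the cusp.

Several ingredients are borrowed.  The Hessian bound is a form of the Morrey--Kohn--H\"ormander
identity, used for harmonic functions by Grauert and Riemenschneider~\cite{gr}.  Producing
pluriharmonic functions by potential theory is the method of Napier and Ramachandran~\cite{nr} and of
Delzant and Gromov~\cite{dg}.  The equivariant pluriharmonic maps that we use in the absence of
property~(T) are due to Mok~\cite{mok}, Korevaar and Schoen~\cite{ks}, and Shalom~\cite{shalom}.
Liouville theorems for \emph{continuous} leafwise holomorphic functions on compact laminations,
where the maximum principle is available, were proved by Feres and Zeghib~\cite{fz}.

Section~\ref{sec:averages} sets up integration over \(X \times N\).
Sections~\ref{sec:sublevel} and~\ref{sec:pluriharmonic} carry out the two limits that prove
Lemma~\ref{lem:key}.  Section~\ref{sec:property-T} deduces Theorem~\ref{thm:main}, together with a
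sharp bound on the spectral gap.  Section~\ref{sec:symmetric} proves
Theorem~\ref{thm:classification}.

\medskip\noindent\textbf{Use of AI tools.}  The arguments and the text of this paper were produced by
an AI model.

\section{Invariant Averages and Spectral Gaps}
\label{sec:averages}

Fix a K\"ahler geometry \((N,G)\) with K\"ahler form \(\omega\).  Integrals of functions on \(N\) are
taken with respect to the Riemannian volume.  We put \(d^{c} = i(\bar\partial - \partial)\), so that
the eigenvalues of \(dd^{c} f\) with respect to \(\omega\) add up to \(\Delta f\).  The sum of their
squares is denoted by \(\abs{dd^{c} f}^{2}\).  Plurisubharmonic functions are not identically
\(-\infty\) and carry the \(L^{1}_{\loc}\) topology.  The letter \(C\) stands for constants that may
change from line to line.

Since the action on \(N\) is proper and cocompact, we can fix a non-negative
\(c \in C_{c}^{\infty}(N)\) and a Haar measure on \(G\) such that
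\[
  \int_{N} c = 1 \qquad \text{and} \qquad \int_{G} c(gz)\, dg = 1 \quad \text{for all } z \in N.
\]
Let \(G \acts (X,\mu)\) be a p.m.p.\ action.  A \emph{field} is a jointly measurable family
\(f = (f_{x})_{x \in X}\) of functions or differential forms on \(N\) with \(g^{*}f_{gx} = f_{x}\).
The symbols \(\Prob\), \(\E\), and \(\Var\) refer to the probability measure
\(\mu \otimes c\, d\mathrm{vol}\) on \(X \times N\).  Thus \(\E f = \int_{X}\int_{N} c f_{x}\, d\mu\).

\begin{lemma}
  \label{lem:stokes}
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item For each compact \(S \subseteq N\) there is \(C\) such that
    \(\int_{X}\int_{S} f_{x}\, d\mu \le C\, \E f\) for all fields \(f \ge 0\).
  \item Let \(P\) be \(d\) or \(dd^{c}\), and let \(\Theta\) be a field of forms of degree \(2n-1\) or
    \(2n-2\), respectively, with \(\E\abs{\Theta} < \infty\).  Then
    \(\int_{X}\int_{N} Pc \wedge \Theta_{x}\, d\mu = 0\).
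  \end{enumerate}
\end{lemma}

\begin{proof}
  After averaging over \(X\), we may assume that \(f\) and \(\Theta\) are \(G\)-invariant.  Insert the
  factor \(1 = \int_{G} c(gz)\, dg\) and replace \(z\) by \(g^{-1}z\).  This gives
  \[
    \int_{S} f = \int_{N} c f \int_{G} \one_{S} \circ g^{-1}\, dg, \qquad
    \int_{N} Pc \wedge \Theta = \int_{N} c\, P\Bigl(\int_{G} c \circ g^{-1}\, dg\Bigr) \wedge \Theta .
  \]
  The first inner integral is bounded on \(\supp c\) by properness.  The second equals \(1\) by
  unimodularity, and \(P1 = 0\).
\end{proof}

We will use part~(b) in the following forms: \(\langle V, \nabla c\rangle\) integrates to zero over
\(X \times N\) for every integrable field of vectors \(V\), and so does \(f\Delta c\) for every
integrable field of functions~\(f\).

\begin{lemma}
  \label{lem:bounded}
  If a measurable plurisubharmonic function \(u\) is bounded above by a constant, then almost every
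  \(u_{x}\) is constant.
\end{lemma}

\begin{proof}
  The field \(v = e^{u}\) is bounded and subharmonic.  By Lemma~\ref{lem:stokes}(b), for almost every
  \(x\) the positive measure \(\Delta v_{x}\) vanishes on \(\{c > 0\}\).  Countably many translates of
  this set cover \(N\), so almost every \(v_{x}\) is harmonic.  The same applies to \(v^{2}\), and
  hence \(2\abs{\nabla v_{x}}^{2} = \Delta v_{x}^{2} = 0\).
\end{proof}

\begin{definition}
  The \emph{spectral gap} \(\lambda(X)\) of the action is the largest \(\lambda \ge 0\) such that
  \(\lambda \Var f \le \E\abs{\nabla f}^{2}\) for all bounded real fields \(f\) with
  \(f_{x} \in W^{1,2}_{\loc}(N)\).
\end{definition}

\begin{lemma}
  \label{lem:gap}
  If \(G\) has property \textup{(T)} and the action is ergodic, then \(\lambda(X) > 0\).
\end{lemma}

\begin{proof}
  Let \(Q \subseteq G\) be a compact Kazhdan set, and let \(S\) be a connected, relatively compact
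  smooth domain containing \(\supp c\) and \(Q \cdot \supp c\).  For a field \(f\), put
  \(m(x) = \int c f_{x}\).  Then \(m(g^{-1}x) = \int c\, (f_{x} \circ g)\).  By the Poincar\'e
  inequality on \(S\), for \(g \in Q\) we have
  \[
    \int_{N} c\, \abs{f_{x} - m(x)}^{2} + \abs{m(g^{-1}x) - m(x)}^{2}
    \le C \int_{S} \abs{\nabla f_{x}}^{2}.
  \]
  Integrate over \(X\) and use Lemma~\ref{lem:stokes}(a).  The bound on the second term and
  property~(T) give \(\Var m \le C\, \E\abs{\nabla f}^{2}\).  The bound on the first term then gives
  the same estimate for \(\Var f\).
\end{proof}

\section{Pseudoconvex Sublevel Sets}
\label{sec:sublevel}

This section replaces an arbitrary measurable plurisubharmonic function by a random function with
controlled moments.  We need two deterministic estimates.  For \(n \ge 2\), put
\(\Omega = \omega^{n-2}/(n-2)!\).

\begin{lemma}
  \label{lem:hessian}
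  Let \(n \ge 2\), and let \(U \subseteq N\) be an open set that meets each coordinate ball in a
  pseudoconvex set.  Let \(w\) be a real function such that \(\eta w \in W^{1,2}_{0}(U)\) for all
  \(\eta \in C_{c}^{\infty}(N)\).  Suppose that \(w\) is smooth on \(U\) and \(\abs{\Delta w} \le 1\)
  there.  Then for every non-negative \(\chi \in C_{c}^{\infty}(N)\),
  \[
    \int_{U} \chi \abs{dd^{c} w}^{2} \le \int_{N} \chi
    + \int_{N} dd^{c}\chi \wedge dw \wedge d^{c}w \wedge \Omega .
  \]
\end{lemma}

\begin{proof}
  Let \(V\) be a smoothly bounded open set, and let \(v \in C^{\infty}(\overline{V})\) vanish on
  \(\partial V\).  The pullback of \(dv\) to \(\partial V\) is zero, and the forms
  \(dv \wedge d^{c}\chi\) and \(d\chi \wedge d^{c}v\) have the same \((1,1)\)-part.  Stokes' theorem
  therefore gives
  \[
    \int_{V} dd^{c}\chi \wedge dv \wedge d^{c}v \wedge \Omega
    = \int_{V} d\chi \wedge d^{c}v \wedge dd^{c}v \wedge \Omega .
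  \]
  We apply Stokes' theorem again and use
  \((dd^{c}v)^{2} \wedge \Omega = ((\Delta v)^{2} - \abs{dd^{c}v}^{2})\, d\mathrm{vol}\).  The result
  is
  \begin{equation}
    \label{eq:bochner}
    \int_{V} dd^{c}\chi \wedge dv \wedge d^{c}v \wedge \Omega
    = \int_{V} \chi \bigl(\abs{dd^{c}v}^{2} - (\Delta v)^{2}\bigr)
    + \int_{\partial V} \chi\, d^{c}v \wedge dd^{c}v \wedge \Omega .
  \end{equation}
  Suppose that \(V\) has a plurisubharmonic defining function \(\rho\), and write \(v = q\rho\).  On
  \(\partial V\) we have \(d^{c}v \wedge dd^{c}v = q^{2}\, d^{c}\rho \wedge dd^{c}\rho\), so the
  boundary term in~\eqref{eq:bochner} is non-negative.

  The inequality to be proved is linear in \(\chi\), so we may assume that \(\chi\) is supported in a
  small coordinate ball \(B\).  Take \(\eta \in C_{c}^{\infty}(B)\) equal to \(1\) near
  \(\supp\chi\).  Then \(\eta w \in W^{1,2}_{0}(U \cap B)\).  Exhaust \(U \cap B\) by regular sublevel
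  sets \(V_{j}\) of a smooth plurisubharmonic exhaustion function.  Let \(v_{j}\) be the orthogonal
  projection of \(\eta w\) onto \(W^{1,2}_{0}(V_{j})\) for the Dirichlet inner product.  Then
  \(v_{j} \to \eta w\) in \(W^{1,2}\).  Moreover, \(\Delta v_{j} = \Delta(\eta w)\) on \(V_{j}\), and
  the right-hand side is smooth on \(\overline{V}_{j}\).  Hence
  \(v_{j} \in C^{\infty}(\overline{V}_{j})\).  As \(v_{j} - \eta w\) is harmonic on \(V_{j}\), it
  tends to zero with all derivatives on compact subsets of \(U \cap B\).  By~\eqref{eq:bochner},
  \[
    \int_{V_{j}} \chi \abs{dd^{c}v_{j}}^{2} \le \int_{N} \chi
    + \int_{V_{j}} dd^{c}\chi \wedge dv_{j} \wedge d^{c}v_{j} \wedge \Omega ,
  \]
  and Fatou's lemma completes the proof.
\end{proof}

\begin{lemma}
  \label{lem:harnack}
  Suppose that \(N\) is not compact.  For each compact \(S \subseteq N\) there are a compact set
  \(S' \supseteq S\) and a constant \(C\) such that every real function \(f\) that is smooth near
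  \(S'\) satisfies
  \[
    \norm{f}_{C^{1}(S)} \le C \Bigl( \min_{S} f^{+} + \norm{f^{-}}_{L^{2}(S')}
    + \sup_{S'} \abs{\Delta f} \Bigr).
  \]
  If \(\Delta f = 1\), the same bound holds for each norm \(\norm{f}_{C^{j}(S)}\), with \(C\)
  depending on \(j\).
\end{lemma}

\begin{proof}
  Let \(S'\) be the closure of a connected, relatively compact smooth domain containing \(S\).  Write
  \(f = f_{0} + f_{1}\), where \(f_{0}\) is harmonic in this domain and \(f_{1}\) vanishes on its
  boundary.  Then \(\norm{f_{1}}_{C^{1}(S')} \le C \sup_{S'}\abs{\Delta f}\).  The function
  \(f_{0}^{-}\) is subharmonic, so on a slightly smaller connected domain it is bounded by
  \(m = C\norm{f_{0}^{-}}_{L^{2}(S')}\).  Apply Harnack's inequality to \(f_{0} + m\), and then
  interior elliptic estimates.
\end{proof}

In the next statement, the underlying action is that of \(G\) on \(C^{\infty}(N,\R)\), and \(h\) is
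the tautological field.

\begin{proposition}
  \label{prop:poisson-equation}
  Suppose that a p.m.p.\ action \(G \acts X\) with \(\lambda = \lambda(X) > 0\) has a non-constant
  measurable plurisubharmonic function.  Then there is a \(G\)-invariant probability measure on
  \(C^{\infty}(N,\R)\) such that
  \begin{enumerate}
  \item \(\Delta h = 1\) almost surely;
  \item \(\E\abs{dd^{c}h}^{2} \le 1\) and \(\E (h^{-})^{2} \le 4/\lambda^{2}\);
  \item \(\Prob(h > t) \le 2/(\lambda t)\) for all \(t > 0\);
  \item \(\lambda \Var \psi(h) \le \int_{\R} (\psi')^{2}\) for all \(\psi \in C_{c}^{1}(\R)\).
  \end{enumerate}
\end{proposition}

\begin{proof}
  Let \(u\) be the given function.  Its existence implies that \(N\) is not compact.  Fix an integer
  \(k \ge 1\) and put \(U_{x} = \{u_{x} < k\}\).  This set is open and meets coordinate balls in
  pseudoconvex sets.  The number \(p = \Prob(u \ge k)\) is positive.  Indeed, otherwise almost every
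  \(u_{x}\) would be at most \(k\) almost everywhere, hence everywhere, contrary to
  Lemma~\ref{lem:bounded}.  Put \(\sigma = \lambda p/k\).

  \textbf{Step 1: The exit time.}  For a relatively compact smooth open set \(V\), let \(w_{V}\) solve
  \begin{equation}
    \label{eq:exit}
    -\Delta w + \sigma w = 1
  \end{equation}
  in \(V\) with zero boundary values, and extend it by zero.  By the maximum principle,
  \(0 \le w_{V} \le 1/\sigma\) and \(w_{V}\) increases with \(V\).  Let \(w_{x}\) be the supremum of
  \(w_{V}\) over all \(V\) with \(\overline{V} \subseteq U_{x}\).  A fixed countable family of sets
  \(V\) suffices to compute it, so \(w\) is a field.  The function \(w_{x}\) vanishes outside
  \(U_{x}\).  On \(U_{x}\) it is smooth and solves~\eqref{eq:exit}, so \(-1 \le \Delta w_{x} \le 0\)
  there.

  Testing the equation for \(w_{V}\) against \(\eta^{2}w_{V}\), where \(\eta \in C_{c}^{\infty}(N)\),
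  bounds \(\int \eta^{2}\abs{\nabla w_{V}}^{2}\) in terms of \(\eta\) and \(\sigma\) only.  Therefore
  \(\eta w_{x} \in W^{1,2}_{0}(U_{x})\) and \(\E\abs{\nabla w}^{2} < \infty\).  Now
  Lemma~\ref{lem:hessian} with \(\chi = c\) and Lemma~\ref{lem:stokes}(b) give
  \begin{equation}
    \label{eq:hessian-bound}
    \E\bigl[\one_{U} \abs{dd^{c}w}^{2}\bigr] \le 1 .
  \end{equation}
  For \(n = 1\) this bound is immediate, since \(\abs{dd^{c}w} = \abs{\Delta w}\).

  \textbf{Step 2: Tail estimates.}  Let \(\beta \in C^{1}(\R)\) with \(\beta(0) = 0\).
  Test~\eqref{eq:exit} against \(c\beta(w_{x}) \in W^{1,2}_{0}(U_{x})\) and integrate over \(X\).  The
  term containing \(\nabla c\) vanishes by Lemma~\ref{lem:stokes}(b), which leaves
  \begin{equation}
    \label{eq:energy}
    \E\bigl[\beta'(w)\abs{\nabla w}^{2}\bigr] = \E\bigl[\beta(w)(1 - \sigma w)\bigr].
  \end{equation}
  Take \(\beta(t) = t\).  Since \(w\) vanishes with probability at least \(p\), we get
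  \[
    \lambda p\, (\E w)^{2} \le \lambda \Var w \le \E\abs{\nabla w}^{2} \le \E w ,
  \]
  and therefore
  \begin{equation}
    \label{eq:small-mass}
    \E[\sigma w] \le 1/k .
  \end{equation}

  Let \(s\) be a median of \(w\) and put \(h_{k} = s - w\).  Given \(\psi \in C^{1}(\R)\),
  apply~\eqref{eq:energy} to \(\beta(t) = \int_{s-t}^{s} (\psi')^{2}\).  This yields
  \begin{equation}
    \label{eq:variance}
    \lambda \Var \psi(h_{k}) \le \E\bigl[\psi'(h_{k})^{2}\abs{\nabla h_{k}}^{2}\bigr]
    \le \int_{\R} \psi'(t)^{2}\, \Prob(h_{k} < t)\, dt .
  \end{equation}
  By approximation, the inequality between the outer terms also holds for piecewise linear \(\psi\).
  If \(\psi(h_{k})\) vanishes with probability at least \(1/2\), then
  \(\E\psi(h_{k})^{2} \le 2\Var\psi(h_{k})\).  The choice \(\psi(t) = t^{-}\) thus gives
  \(\lambda \E(h_{k}^{-})^{2} \le 2\E h_{k}^{-}\), and the choice \(\psi(t) = \min(t^{+},T)\) gives
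  \(\lambda T^{2}\Prob(h_{k} \ge T) \le 2T\).  Hence
  \begin{equation}
    \label{eq:tails}
    \E(h_{k}^{-})^{2} \le 4/\lambda^{2}, \qquad \Prob(h_{k} \ge T) \le 2/(\lambda T).
  \end{equation}

  \textbf{Step 3: The limit.}  Let \(k \to \infty\).  Let \(S \supseteq \supp c\) be the closure of a
  relatively compact smooth domain, and let \(S'\) be as in Lemma~\ref{lem:harnack}.  Each \(u_{x}\)
  is bounded above on \(S'\), so the \(\mu\)-measure of the event \(S' \subseteq U_{x}\) tends to
  \(1\).  On this event \(h_{k}\) is smooth near \(S'\) and \(\abs{\Delta h_{k}} \le 1\) there.  We
  have
  \[\mu\bigl(\min\nolimits_{S} h_{k} \ge T\bigr) \le \Prob(h_{k} \ge T).\]
  So~\eqref{eq:tails} and Lemma~\ref{lem:stokes}(a) show that \(\min_{S}h_{k}^{+}\) and
  \(\norm{h_{k}^{-}}_{L^{2}(S')}\) are bounded in probability.  By Lemma~\ref{lem:harnack}, the laws
  of \(h_{k}\) are tight in \(L^{2}(S)\) for every such \(S\), and hence in \(L^{2}_{\loc}(N)\).  Pass
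  to a weakly convergent subsequence.  The limit law is \(G\)-invariant.

  On \(U_{x}\) we have \(\Delta h_{k} = 1 - \sigma w\).  By~\eqref{eq:small-mass}, the limit satisfies
  \(\Delta h = 1\) in the sense of distributions, and so it is smooth.  For \(L > 0\), the functional
  \[f \mapsto \min\Bigl(L, \int c\abs{dd^{c}f}^{2}\Bigr)\]
  is lower semicontinuous on \(L^{2}_{\loc}(N)\), if the integral is read as \(\infty\) when
  \(dd^{c}f\) is not square integrable for this weight.  By~\eqref{eq:hessian-bound}, its mean at
  \(h_{k}\) is at most \(1 + L\mu(\supp c \not\subseteq U_{x})\), which tends to \(1\).  Letting
  \(L \to \infty\) gives \(\E\abs{dd^{c}h}^{2} \le 1\).  The bounds~\eqref{eq:tails} pass to the limit
  by lower semicontinuity as well.  Item~(4) follows from~\eqref{eq:variance}, because
  \(\int c\psi(f)\) and \(\int c\psi(f)^{2}\) are bounded continuous functions of \(f\).
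\end{proof}

\section{Positive Pluriharmonic Functions}
\label{sec:pluriharmonic}

The function \(h\) exceeds \(T\) with probability \(O(1/T)\).  Its Hessian and its negative part have
second moments, so they reach size \(T\) only with probability \(O(1/T^{2})\).  We exploit this
difference by rescaling both the function and the measure.

\begin{lemma}
  \label{lem:key}
  Suppose that a p.m.p.\ action \(G \acts X\) with \(\lambda = \lambda(X) > 0\) has a non-constant
  measurable plurisubharmonic function.  Then there is a \(G\)-invariant Borel measure \(\nu\) on
  \(\mathcal{P}\) such that \(\nu\{f : f(o) > t\} \le C/t\) for some \(C\) and all \(t > 0\), and
  \begin{align}
    \label{eq:flux}
    \int_{\mathcal{P}} \int_{N} c\, b(f) \abs{\nabla f}^{2}\, d\nu(f) &= \int_{0}^{\infty} b, \\
    \label{eq:poincare}
    \lambda \int_{\mathcal{P}} \int_{N} c\, \psi(f)^{2}\, d\nu(f) &\le \int_{0}^{\infty} (\psi')^{2}
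  \end{align}
  for all non-negative \(b \in C_{c}(0,\infty)\) and all \(\psi \in C^{1}_{c}(0,\infty)\).
\end{lemma}

\begin{proof}
  Let \(h\) be given by Proposition~\ref{prop:poisson-equation}.  For a compact
  \(S \supseteq \supp c\), consider the random variable
  \[Q_{S} = 1 + \norm{h^{-}}_{L^{2}(S')} + \norm{dd^{c}h}_{L^{2}(S')} .\]
  It has a finite second moment by Lemma~\ref{lem:stokes}(a).  Lemma~\ref{lem:harnack} gives
  \begin{equation}
    \label{eq:pointwise}
    \norm{h}_{C^{j}(S)} \le C_{j,S}\bigl(\min\nolimits_{S} h^{+} + Q_{S}\bigr).
  \end{equation}
  Together with item~(3) of the proposition, this shows that
  \(\Prob(\norm{h}_{C^{j}(S)} > t) \le C_{j,S}/t\), with a larger constant.

  For \(T \ge 1\), let \(\nu_{T}\) be \(T\) times the law of \(h/T\).  This is a \(G\)-invariant
  measure on the Fr\'echet space \(C^{\infty}(N,\R)\), and
  \begin{equation}
    \label{eq:uniform-tail}
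    \nu_{T}\{f : \norm{f}_{C^{j}(S)} > t\} \le C_{j,S}/t
  \end{equation}
  uniformly in \(T\).  Closed bounded subsets of \(C^{\infty}(N,\R)\) are compact.  Hence, outside any
  neighborhood of \(0\), the measures \(\nu_{T}\) have bounded mass and are tight.  By Prokhorov's
  theorem and a diagonal argument, there are a sequence \(T \to \infty\) and a measure \(\nu\) on
  \(C^{\infty}(N,\R) \setminus \{0\}\) such that \(\int \Phi\, d\nu_{T} \to \int \Phi\, d\nu\) for all
  bounded continuous \(\Phi\) that vanish near \(0\).  This class of test functions is
  \(G\)-invariant, so \(\nu\) is \(G\)-invariant.  It also inherits~\eqref{eq:uniform-tail}, which
  contains the required bound for \(f(o)\).

  For every \(\epsilon > 0\),
  \[
    \nu_{T}\bigl\{\norm{f^{-}}_{L^{2}(S')} + \norm{dd^{c}f}_{L^{2}(S')} > \epsilon\bigr\}
    \le T\, \Prob(Q_{S} > \epsilon T) \le \frac{\E Q_{S}^{2}}{\epsilon^{2}T} \to 0 .
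  \]
  The set on the left is open, so it is \(\nu\)-null.  Thus \(\nu\) is concentrated on non-zero,
  non-negative pluriharmonic functions, and these are positive.

  To prove~\eqref{eq:poincare}, apply item~(4) of the proposition to \(\psi(\cdot/T)\).  By
  item~(3), \(\E\psi(h/T) = O(1/T)\).  Therefore
  \[
    \iint c\,\psi(f)^{2}\, d\nu_{T}(f) = T \Var\psi(h/T) + O(1/T)
    \le \frac{1}{\lambda}\int_{0}^{\infty}(\psi')^{2} + O(1/T),
  \]
  and we may pass to the limit.

  It remains to prove~\eqref{eq:flux}.  Put \(\beta(t) = \int_{t}^{\infty} b\).
  By~\eqref{eq:pointwise}, at the points of \(S\) where \(h\) is below a given constant we have
  \(\abs{\nabla h} \le CQ_{S}\).  Hence the field \(\beta(h)\nabla h\) is integrable.  Its divergence
  is \(\beta(h) - b(h)\abs{\nabla h}^{2}\), so Lemma~\ref{lem:stokes}(b) gives
  \[\E\bigl[b(h)\abs{\nabla h}^{2}\bigr] = \E\beta(h) = \int_{0}^{\infty} b(t)\,\Prob(h < t)\, dt .\]
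  Let \(\Phi(f) = \int c\, b(f)\abs{\nabla f}^{2}\).  Applying the last identity to \(b(\cdot/T)\), we
  find
  \[
    \int \Phi\, d\nu_{T} = \int_{0}^{\infty} b(t)\, \Prob(h < Tt)\, dt \to \int_{0}^{\infty} b .
  \]
  The function \(\Phi\) is continuous and vanishes near \(0\), but it is not bounded.  However, if
  \(\Phi(h/T) \ne 0\), then \(\min_{S} h \le CT\).  So~\eqref{eq:pointwise} gives
  \(\Phi(h/T) \le C_{0}(1 + Q_{S}/T)^{2}\) for some constant \(C_{0}\).  For \(L \ge 4C_{0}\), the
  inequality \(\Phi(h/T) > L\) forces \(Q_{S} > T\), and consequently
  \[\int_{\{\Phi > L\}} \Phi\, d\nu_{T} \le 4C_{0}\, \E Q_{S}^{2}/T \to 0 .\]
  Thus \(\int \min(\Phi,L)\, d\nu = \int b\) for all large \(L\), and~\eqref{eq:flux} follows.
\end{proof}

\section{Property (T) and Measurable Holomorphic Functions}
\label{sec:property-T}

The first consequence of Lemma~\ref{lem:key} is quantitative and does not require \(N\) to be simply
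connected.  Let
\[\kappa(N) = \sup\{\abs{\nabla f(z)}/f(z) : f \in \mathcal{P},\ z \in N\}.\]
This number is finite by Harnack's inequality and cocompactness.  The following bound is reminiscent
of Ledrappier's inequality between the bottom of the spectrum and the entropy of Brownian
motion~\cite{ledrappier}, with pluriharmonic functions in place of harmonic ones.

\begin{theorem}
  \label{thm:spectral}
  If a p.m.p.\ action \(G \acts X\) has a non-constant measurable plurisubharmonic function, then
  \(\lambda(X) \le \kappa(N)^{2}/4\).
\end{theorem}

\begin{proof}
  We may assume that \(\lambda = \lambda(X) > 0\).  For \(\psi \in C_{c}^{1}(0,\infty)\),
  apply~\eqref{eq:flux} to \(b(t) = \psi(t)^{2}/t^{2}\) and then use~\eqref{eq:poincare}:
  \[
    \int_{0}^{\infty} \frac{\psi(t)^{2}}{t^{2}}\, dt
    \le \kappa(N)^{2} \iint c\, \psi(f)^{2}\, d\nu(f)
    \le \frac{\kappa(N)^{2}}{\lambda} \int_{0}^{\infty} (\psi')^{2}.
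  \]
  This is Hardy's inequality, whose best constant is \(4\).
\end{proof}

We now turn to the main theorem.  We quote three results.
\begin{itemize}
\item If \(G\) has property~(T), then every continuous affine isometric action of \(G\) on a real
  Hilbert space has a fixed point (Delorme; see~\cite[Thm.~2.12.4]{bhv}).
\item If \(G\) is compactly generated and does not have property~(T), then it has such an action
  without almost fixed points.  That is, there is no sequence of points \(\xi_{k}\) with
  \(\norm{g\xi_{k} - \xi_{k}} \to 0\) uniformly on compact subsets of \(G\) (Shalom~\cite{shalom};
  see also~\cite[Sec.~3.2]{bhv}).
\item The non-constant entire functions on \(\C\) carry a translation-invariant probability measure
  (Weiss~\cite{weiss}).
\end{itemize}
The group of a K\"ahler geometry is compactly generated, because \(N\) is connected.

\begin{theorem}
  \label{thm:main}
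  For a K\"ahler geometry \((N,G)\) with \(N\) simply connected, the following are equivalent.
  \begin{enumerate}
  \item \(G\) does not have Kazhdan's property \textup{(T)}.
  \item Some p.m.p.\ action of \(G\) has a non-constant measurable holomorphic function.
  \item Some p.m.p.\ action of \(G\) has a non-constant measurable plurisubharmonic function.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Taking real parts shows that (2) implies (3).

  \textbf{(3) implies (1).}  Suppose that (3) holds and that \(G\) has property~(T).  Passing to an
  ergodic component, we may assume that \(\lambda(X) > 0\) by Lemma~\ref{lem:gap}.  Let \(\nu\) be the
  measure from Lemma~\ref{lem:key}.  Since \(N\) is simply connected, each \(f \in \mathcal{P}\) is
  the real part of a unique holomorphic function \(\phi_{f}\) with \(\phi_{f}(o) = f(o)\).  For
  \(z \in N\), define a function \(\Psi(z)\) on \(\mathcal{P}\) by
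  \[\Psi(z)(f) = e^{-\phi_{f}(z)} - e^{-\phi_{f}(o)} .\]
  On a compact connected set containing \(o\), Harnack's inequality gives \(f \ge f(o)/C\) and
  \(\abs{d\phi_{f}} \le Cf(o)\).  Hence, locally uniformly in \(z\),
  \[\abs{\Psi(z)(f)} \le C f(o)\, e^{-f(o)/C}.\]
  The right-hand side belongs to \(L^{2}(\nu)\).  Indeed, the set \(\{2^{j} < f(o) \le 2^{j+1}\}\) has
  measure at most \(C2^{-j}\), and \(\sum_{j \in \Z} 2^{j}e^{-2^{j}/C}\) converges.  Thus \(\Psi\) is a
  holomorphic map from \(N\) to the Hilbert space \(L^{2}(\nu)\).  It is not constant,
  because by~\eqref{eq:flux} the non-constant functions have positive \(\nu\)-measure.

  For \(g \in G\), the functions \(\phi_{f} \circ g\) and \(\phi_{f \circ g}\) differ by an imaginary
  constant.  Since \(\nu\) is invariant, it follows that
  \[\norm{\Psi(gz) - \Psi(gz')} = \norm{\Psi(z) - \Psi(z')} \qquad \text{for all } z, z' \in N.\]
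  The maps \(\Psi(z) \mapsto \Psi(gz)\) therefore extend to a continuous affine isometric action of
  \(G\) on the closed real affine span of \(\Psi(N)\).  Let \(\xi\) be a fixed point.  The function
  \(\norm{\Psi - \xi}^{2}\) is \(G\)-invariant, so it attains its maximum on \(N\).  Its Laplacian is
  \(2\abs{\nabla\Psi}^{2}\).  By the maximum principle, \(\Psi\) is constant, which is a contradiction.

  \textbf{(1) implies (2).}  We first construct an equivariant pluriharmonic map, following
  \cite{mok,ks,shalom}.  Let \(G\) act by affine isometries without almost fixed points on a real
  Hilbert space \(\mathcal{H}\), which we may take to be separable.  Denote the linear part of the
  action by \(\pi\).  Smooth equivariant maps \(N \to \mathcal{H}\) exist; one example is
  \(z \mapsto \int_{G} c(g^{-1}z)\, (g \cdot 0)\, dg\).  Choose a sequence \(\tilde f_{k}\) of such
  maps that minimizes the energy \(\int c\abs{d\tilde f_{k}}^{2}\), and put
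  \(\xi_{k} = \int c\tilde f_{k}\).

  By the parallelogram law and Lemma~\ref{lem:stokes}(a), the sequence \(d\tilde f_{k}\) is Cauchy in
  \(L^{2}_{\loc}\).  Hence \(\tilde f_{k} - \xi_{k}\) converges in \(W^{1,2}_{\loc}\) to a map \(f\)
  with \(g^{*}df = \pi(g)\, df\).  This map is not constant, since otherwise
  \[g\xi_{k} - \xi_{k} = \int c\, (\tilde f_{k} \circ g - \xi_{k})\]
  would tend to zero uniformly on compact subsets of \(G\).  Given
  \(\varphi \in C_{c}^{\infty}(N,\mathcal{H})\), we may vary the maps \(\tilde f_{k}\) in the direction
  \(v(z) = \int_{G} \pi(g)\varphi(g^{-1}z)\, dg\).  Minimality gives
  \[0 = \int_{N} c\, \langle df, dv\rangle = \int_{N} \langle df, d\varphi\rangle .\]
  So the coordinates \(f_{j}\) of \(f\) in an orthonormal basis are harmonic, and
  \(\sum_{j}\abs{df_{j}}^{2}\) is locally bounded.

  If \(n \ge 2\), apply~\eqref{eq:bochner} to \(f_{j}\) with \(V = N\) and \(\chi = c\), and sum over
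  \(j\).  The form \(\sum_{j} df_{j} \wedge d^{c}f_{j}\) is \(G\)-invariant, so
  Lemma~\ref{lem:stokes}(b) gives \(\int c\sum_{j}\abs{dd^{c}f_{j}}^{2} = 0\).  The last sum is
  invariant too, and hence vanishes on \(N\).  In all dimensions, then, each \(f_{j}\) is
  pluriharmonic, and we can write \(f_{j} - f_{j}(o) = \operatorname{Re}\phi_{j}\) with \(\phi_{j}\)
  holomorphic and \(\phi_{j}(o) = 0\).

  Let \(\gamma_{j}\) be independent standard complex Gaussian variables.  The sum
  \(\sum_{j}\abs{\phi_{j}}^{2}\) is locally bounded, so the series
  \(\Gamma = \sum_{j}\gamma_{j}\phi_{j}\) converges almost surely in \(L^{2}_{\loc}\), and therefore in
  \(\mathcal{O}(N)\).  Its sum is almost surely non-constant.  The Gaussian form \(d\Gamma\) has
  covariance \(4\sum_{j} \partial f_{j}(z) \otimes \bar\partial f_{j}(z')\), which is \(G\)-invariant
  because \(\pi\) is orthogonal.  Thus \(\Gamma \circ g - \Gamma(go)\) has the same law as \(\Gamma\).

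  Finally, let \(W\) be a random non-constant entire function on \(\C\) with translation-invariant
  law, independent of \(\Gamma\).  The function \(F = W \circ \Gamma\) is non-constant, and
  \[F \circ g = W\bigl(\,\cdot + \Gamma(go)\bigr) \circ \bigl(\Gamma \circ g - \Gamma(go)\bigr).\]
  Conditionally on \(\Gamma\), the function \(W(\,\cdot + \Gamma(go))\) has the law of \(W\).  Hence
  \(F \circ g\) has the law of \(F\), and this law is the required invariant measure on
  \(\mathcal{O}(N)\).
\end{proof}

The non-constant functions form an invariant Borel subset of \(\mathcal{O}(N)\), and any invariant
measure that charges it can be conditioned on it.  Applying Theorem~\ref{thm:main} to a deck group,
we obtain the following.

\begin{corollary}
  \label{cor:kahler-groups}
  The fundamental group of a compact K\"ahler manifold \(M\) has property \textup{(T)} if and only
  if every \(\pi_{1}(M)\)-invariant probability measure on \(\mathcal{O}(\widetilde{M})\) is
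  concentrated on the constants.
\end{corollary}

\section{Separating Functions on Symmetric Spaces}
\label{sec:symmetric}

In this section \(N = \C^{d} \times D\) and \(G = \C^{d} \times \Aut(D)^{\circ}\).  The
\emph{Poisson action} is the action of \(G\) on the configurations of a Poisson point process on \(G\)
with Haar intensity.  It is free on an invariant set of full measure.  By the chaos decomposition,
its Koopman representation on functions of mean zero embeds into a multiple of the regular
representation.  The same is then true for its restriction to any closed subgroup, and so every
non-compact closed subgroup acts ergodically.

We use the following standard facts about \(D\); see~\cite{wolf,fk}.  Realize \(D\) as a circled
domain of rank \(r\), so that the stabilizer \(K\) of the origin acts linearly.  There is a totally
geodesic polydisk \(\D^{r} \subseteq D\), cut out by a linear subspace, whose images under \(K\) cover
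\(D\).  Each of its factors is the orbit of a closed subgroup locally isomorphic to
\(\mathrm{SL}_{2}(\R)\).  We normalize the metric of \(D\) so that its K\"ahler form is
\(dd^{c}\varphi\), where \(\varphi\) is \(K\)-invariant and equals
\(-\sum_{j}\log(1 - \abs{z_{j}}^{2})\) on \(\D^{r}\).  Each factor of the polydisk then has the
Poincar\'e metric of curvature \(-1\).

\begin{proposition}
  \label{prop:domains}
  If \(d = 0\) and \(n \ge 2\), then the Poisson action has no non-constant measurable
  plurisubharmonic function.
\end{proposition}

\begin{proof}
  Up to the action of \(K\), a tangent vector at the origin of length \(2\) has the form
  \(v \in \C^{r}\) with \(\sum\abs{v_{j}}^{2} = 1\).  The disk \(\{\zeta v : \abs{\zeta} < 1\}\) lies
  in \(D\).  By Harnack's inequality on this disk, the derivative of \(f \in \mathcal{P}\) along \(v\)
  is at most \(2f(0)\).  Hence \(\kappa(D) \le 1\).

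  We have \(\Delta\varphi = n\).  At a point of \((0,1)^{r}\) with distinct coordinates,
  \(\nabla\varphi\) is orthogonal to the \(K\)-orbit and is therefore tangent to the polydisk.  So
  \(\abs{\nabla\varphi}^{2} = \sum\abs{z_{j}}^{2} \le n\) at such points, and by invariance and density
  the bound holds everywhere.  For \(\psi \in C_{c}^{\infty}(D)\),
  \[
    n\int\psi^{2} = -2\int\psi\langle\nabla\psi,\nabla\varphi\rangle
    \le 2\sqrt{n}\,\norm{\psi}_{2}\norm{\nabla\psi}_{2}.
  \]
  Thus the spectrum of \(-\Delta\) on \(L^{2}(D)\) lies in \([n/4,\infty)\).  A field of mean zero is
  an equivariant map from \(D\) to the mean-zero subspace of \(L^{2}(X)\).  Equivariant maps
  \(D \to L^{2}(G)\) correspond to elements of \(L^{2}(D)\), with the same norm and energy.  Therefore
  \(\lambda(X) \ge n/4 > \kappa(D)^{2}/4\), and Theorem~\ref{thm:spectral} applies.
\end{proof}

For \(\C^{d} \times \D\), the Poisson action has gap exactly \(\kappa^{2}/4\), so a different argument
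is needed.  We show that the set where a function is large is almost invariant in the hyperbolic
direction, once it is viewed at the right Euclidean scale.  The use of the maximum principle below is
modeled on the theory of analytic set-valued functions~\cite{slodkowski}.

\begin{proposition}
  \label{prop:mixed}
  If \(d \ge 1\) and \(D\) is not a point, then the Poisson action has no non-constant measurable
  holomorphic function.
\end{proposition}

\begin{proof}
  Suppose that \(F\) is such a function.  If almost every \(F_{x}\) were constant along \(\C^{d}\),
  then \(F_{x}(0)\) would be invariant under the ergodic group \(\C^{d}\), and \(F\) would be constant.
  Hence, for some coordinate vector \(e \in \C^{d}\), almost every \(\partial_{e}F_{x}\) is not
  identically zero.  Its zero set is null, so by homogeneity \(\partial_{e}F_{x}(0) \ne 0\) almost
  surely.  Let \(\D\) be a factor of the polydisk, let \(H\) be the corresponding subgroup, and put
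  \(f(\zeta,z) = F(\zeta e, z)\) on \(\C \times \D\).  Almost surely \(f(\cdot,0)\) is non-constant.

  Let \(B = \{\abs{z} \le 1/2\}\), and let \(\mathcal{M}\) be the operator of averaging over hyperbolic
  circles congruent to \(\partial B\).  Its norm on \(L^{2}(\D)\) is less than \(1\).  As in the
  previous proof, the same bound holds on mean-zero fields for the geometry \((\D,H)\).  Hence every
  bounded field \(\Phi\) for this geometry satisfies
  \begin{equation}
    \label{eq:circle-gap}
    \Var\Phi \le C\, \E\abs{\Phi - \mathcal{M}\Phi}^{2}.
  \end{equation}

  Let \(A = \{\abs{f} \ge M\}\), and let \(\epsilon\) be the probability that \(A\) meets
  \(\{0\} \times B\).  Then \(\epsilon \to 0\) as \(M \to \infty\), and we assume that
  \(\epsilon < 1/2\).  The random variable \(\rho = \min\{\abs{\zeta} : (\zeta,0) \in A\}\) is finite
  by Liouville's theorem, and it has a positive median.  Rescale \(\zeta\) so that this median is
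  \(1\).  This changes neither \(\epsilon\) nor the constant in~\eqref{eq:circle-gap}.  Fix a smooth
  \(\chi : \C \to [0,1]\) that equals \(1\) on \(\{\abs{\zeta} \le 1/2\}\) and is compactly supported
  in the open unit disk.  Define an upper semicontinuous field by
  \[\Phi(z) = \max\{\chi(\zeta) : (\zeta,z) \in A\},\]
  where the maximum of the empty set is \(0\).  We have \(\Phi(0) = 0\) with probability at least
  \(1/2\).  The closed unit disk is covered by seven closed disks of radius \(1/2\), so by translation
  invariance \(\Phi(0) = 1\) with probability at least \(1/14\).  Thus \(\Var\Phi\) is bounded below
  independently of \(M\).

  Let \(Y\) be the compact set of those \(\zeta \in \overline{\D}\) for which \(A\) meets
  \(\{\zeta\} \times B\).  Its Euclidean area \(\abs{Y}\) has mean \(\pi\epsilon\).  We claim that
  \begin{equation}
    \label{eq:submean}
    \Phi(0) \le \mathcal{M}\Phi(0) + C\abs{Y}^{1/2}.
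  \end{equation}
  Take an open set \(Y' \supseteq Y\).  Let \(v\) vanish on the unit circle and solve the Euclidean
  Poisson equation \(\Delta v = (1 - \one_{Y'})\Delta\chi\) in the unit disk.  Then \(v\) is harmonic
  on \(Y' \cap \D\).  The Green function of the disk is bounded in \(L^{2}\), uniformly in its pole,
  so \(\abs{v - \chi} \le \delta := C\abs{Y'}^{1/2}\).  Let \(p\) be continuous on \(B\) and harmonic
  inside, with \(p \ge \Phi\) on \(\partial B\).  In particular, \(p \ge 0\).

  Suppose that \((\zeta_{0},0) \in A\) and \(\abs{\zeta_{0}} < 1\).  The complex curve
  \(\{f = f(\zeta_{0},0)\}\) lies in \(A\).  So the function \(v(\zeta) - p(z)\) is pluriharmonic near
  each point of the curve in the interior of \(\overline{\D} \times B\).  At the points of the curve
  on the boundary of this bidisk, it is at most \(\delta\).  The maximum principle on the curve gives
  \(\chi(\zeta_{0}) \le p(0) + 2\delta\).  Taking the infimum over \(p\) and \(Y'\)
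  proves~\eqref{eq:submean}.

  Since \(0 \le \Phi \le 1\) and \(\E\Phi = \E\mathcal{M}\Phi\), it follows that
  \[
    \E\abs{\Phi - \mathcal{M}\Phi}^{2} \le 2\E(\Phi - \mathcal{M}\Phi)^{+} \le C\epsilon^{1/2}.
  \]
  For large \(M\) this contradicts~\eqref{eq:circle-gap}.
\end{proof}

On the disk we prove the hyperbolic counterpart, modulo null sets, of the Weierstrass theorem
of~\cite{ssw}.  Towers are not available, and we replace them by a one-ended forest along which zeros
and negative Riesz mass are pushed to infinity.  The forest comes from a hierarchy of nets, as in the
work of Conley, Gaboriau, Marks, and Tucker-Drob~\cite{cgmt}.

\begin{theorem}
  \label{thm:weierstrass}
  Let \(G = \Aut(\D)\) act freely on \((X,\mu)\), preserving the measure.  For every Borel equivariant
  map \(x \mapsto Z_{x}\) into the positive divisors on \(\D\), there is a measurable holomorphic
  function \(F\) such that \(Z_{x}\) is the zero divisor of \(F_{x}\) for almost every \(x\).
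\end{theorem}

\begin{proof}
  Distances and balls are hyperbolic throughout.

  \textbf{Step 1: The forest.}  On an invariant set of full measure, the action has a lacunary
  cocompact Borel cross-section~\cite[Thm.~4.2]{kpv}.  For \(k \ge 0\), join distinct points \(y\) and
  \(gy\) of this cross-section if \(\dist(0,g0) \le k+5\).  The resulting Borel graph is locally
  finite, so it has a Borel maximal independent set \(\mathcal{C}_{k}\)~\cite{kst}.  Put
  \(P_{k}(x) = \{g0 : g^{-1}x \in \mathcal{C}_{k}\}\).  The points of \(P_{k}(x)\) are more than
  \(k+5\) apart.  For some integer \(R \ge 2\), independent of \(k\) and \(x\), the open balls of
  radius \(k+R\) around them cover \(\D\).

  Regard the sets \(P_{k}\) as disjoint levels of vertices.  For \(p \in P_{k}\), let \(p^{+}\) be the
  nearest point of \(P_{k+1}\), with ties broken by a Borel linear order on \(\mathcal{C}_{k+1}\).
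  Every vertex has finitely many descendants.  The \((R+2)\)-neighborhood of the geodesic edge
  \([p,p^{+}]\) has area at most \(C(k+1)\).  The balls \(B(p,k/2+1)\) are disjoint and have area at
  least \(e^{k/2}/C\).  Let \(m(z,z')\) be the expected number of \(p \in P_{k}\) for which \(z\) lies
  in this neighborhood and \(z'\) lies in this ball.  The function \(m\) is \(G\)-invariant, and any
  two points of \(\D\) are exchanged by an element of \(G\).  Hence
  \(\int m(0,z)\, dz = \int m(z,0)\, dz\).  It follows that the expected number of edges of level
  \(k\) within distance \(R+2\) of a given point is at most \(C(k+1)e^{-k/2}\).  This is summable in
  \(k\).  After discarding an invariant null set, the \((R+1)\)-neighborhoods of all the edges form a
  locally finite family.

  \textbf{Step 2: Subharmonic weights.}  We claim that for every continuous field \(a \ge 0\) there is
  a smooth field \(u\) with \(u \ge a\) and \(\Delta u \ge a\).

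  Let \(t = \dist(0,\cdot)\).  For large \(L\), the function \(\exp(-L/(R+1-t))\) is strictly
  subharmonic on \(\{1/2 \le t < R+1\}\).  Extend it by zero outward, smoothly and positively inward,
  and multiply by a large constant.  We get a smooth radial function \(\theta\), supported in
  \(\overline{B}(0,R+1)\), and a constant \(C_{1} \ge 1\) such that
  \[\theta \ge \one_{B(0,R)}, \qquad \Delta\theta \ge \one_{B(0,R)} - C_{1}\one_{B(0,1)} .\]
  Write \(\theta_{q}\) for the translate of \(\theta\) centered at \(q\).  For \(p \in P_{k}\), divide
  \([p,p^{+}]\) into \(\ell(p) = k+R+1\) equal parts by points \(q_{0} = p, \dots, q_{\ell(p)} = p^{+}\),
  and let \(u_{p} = \sum_{j} C_{1}^{j}\theta_{q_{j}}\).  Since \(B(q_{j},1) \subseteq B(q_{j+1},R)\),
  \[\Delta u_{p} \ge \one_{B(p,R)} - C_{1}^{\ell(p)+1}\one_{B(p^{+},R)} .\]
  By induction on the level, define
  \[s_{p} = \sup_{B(p,R)} a + \sum_{q \,:\, q^{+} = p} C_{1}^{\ell(q)+1}s_{q} .\]
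  The locally finite sum \(u = \sum_{p} s_{p}u_{p}\) has the required properties, because the balls
  \(B(p,R)\) with \(p \in P_{0}\) cover \(\D\).

  \textbf{Step 3: The \(\bar\partial\)-equation.}  We claim that for every smooth field \(\alpha\) of
  \((0,1)\)-forms there is a smooth field \(v\) with \(\bar\partial v = \alpha\).

  Apply Step~2 to \(a = 7 + \abs{\alpha}^{2}\), and let
  \(\chi_{p} = \theta_{p}/\sum_{q \in P_{0}}\theta_{q}\) for \(p \in P_{0}\).  If
  \(y \in \mathcal{C}_{0}\), then \(0 \in P_{0}(y)\), and the weight
  \(\varphi_{y} = u_{y} + 6\log(1 - \abs{z}^{2})\) satisfies
  \(\partial^{2}\varphi_{y}/\partial z\partial\bar z \ge 1\).  H\"ormander's
  theorem~\cite[Lem.~4.4.1]{hormander} solves \(\bar\partial v_{y} = \chi_{0}\alpha_{y}\) with the
  \(L^{2}(e^{-\varphi_{y}})\)-norm of \(v_{y}\) bounded by a constant times that of the right-hand
  side, both taken in the Euclidean metric.  Since \(\abs{\alpha}^{2}e^{-u} \le 1\), this gives
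  \[\int_{\D} \abs{v_{y}}^{2}e^{-u_{y}}(1 - \abs{z}^{2})^{-6}\, dA \le C,\]
  where \(dA\) is Euclidean area and \(C\) does not depend on \(y\).  By Montel's theorem, the
  solutions that obey this bound form a compact subset of \(C^{\infty}(\D)\).  The Arsenin--Kunugui
  theorem~\cite[Thm.~18.18]{kechris} thus lets us choose \(v_{y}\) as a Borel function of \(y\).  Put
  \[v_{x} = \sum_{g \,:\, g^{-1}x \in \mathcal{C}_{0}} v_{g^{-1}x} \circ g^{-1}.\]
  Let \(S \subseteq \D\) be compact.  The hyperbolic area element is \(4(1 - \abs{z}^{2})^{-2}dA\),
  and \(1 - \abs{z}^{2} \le 4e^{-\dist(0,z)}\).  So the term indexed by \(g\) has \(L^{2}(S)\)-norm at
  most \(C_{S,x}\,e^{-2\dist(0,g0)}\).  There are \(O(e^{t})\) points of \(P_{0}(x)\) in \(B(0,t)\), and
  hence the series converges in \(L^{2}_{\loc}\).  Its sum is a field with
  \(\bar\partial v = \sum_{p}\chi_{p}\alpha = \alpha\), and it is smooth by ellipticity.

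  \textbf{Step 4: The divisor.}  For \(q \in (0,1)\), let \(\eta_{q}\) be a smooth function, Borel in
  \(q\), that equals \(1\) near \([0,q]\) and is supported within distance \(1\) of this segment.
  The principal logarithm of \(z/(z-q)\) is holomorphic off the segment.  So
  \[\phi_{0,q}(z) = \exp\Bigl(\eta_{q}(z)\log\frac{z}{z-q}\Bigr)\]
  extends across the segment as \(z/(z-q)\), and it equals \(1\) off the support of \(\eta_{q}\).
  Define \(\phi_{p,q}\) for all distinct \(p, q \in \D\) by equivariance, and put \(\phi_{p,p} = 1\).

  Attach each point \(q\) of \(Z_{x}\) to its nearest point \(q^{+} \in P_{0}(x)\), breaking ties as
  before.  For a vertex \(p\), let \(n_{p}\) be the number of points of \(Z_{x}\), with multiplicity,
  that are attached to \(p\) or to its descendants.  The product
  \[\phi_{x} = \prod_{q \in Z_{x}}\phi_{q,q^{+}} \prod_{p}\phi_{p,p^{+}}^{\,n_{p}}\]
  is locally finite, and the zeros and poles at the vertices cancel.  Locally, \(\phi_{x}\) is
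  therefore a holomorphic function with divisor \(Z_{x}\) times a smooth function without zeros.
  Hence \(\alpha = \bar\partial\phi/\phi\) extends to a smooth field.  With \(v\) from Step~3, the
  function \(F = \phi e^{-v}\) is as required.
\end{proof}

\begin{theorem}
  \label{thm:classification}
  Let \(N = \C^{d} \times D\) have positive dimension and let \(G = \C^{d} \times \Aut(D)^{\circ}\).
  The following are equivalent.
  \begin{enumerate}
  \item Every free p.m.p.\ action of \(G\) has a separating measurable holomorphic function.
  \item Every free p.m.p.\ action of \(G\) has a non-constant measurable holomorphic function.
  \item The Poisson action of \(G\) has a non-constant measurable holomorphic function.
  \item \(N = \C^{d}\) or \(N = \D\).
  \end{enumerate}
\end{theorem}

\begin{proof}
  If \(F_{x}\) is constant, then \(F_{gx} = F_{x}\) for all \(g\).  So (1) implies (2), and (2) clearly
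  implies (3).  Propositions~\ref{prop:domains} and~\ref{prop:mixed} show that (3) implies (4).

  For \(N = \C^{d}\), item~(1) is the theorem of Duckworth and Slutsky~\cite{ds}.  For \(N = \D\), we
  use their device of recording a label in the position of a companion point.  Let
  \(\mathcal{C}_{0}\) be as in the previous proof, and choose a Borel injection
  \(\iota : \mathcal{C}_{0} \to (0,1/2)\).  Consider the divisor
  \[
    Z_{x} = \sum_{g \,:\, g^{-1}x \in \mathcal{C}_{0}}
    \bigl(2\,[g0] + [\,g\,\iota(g^{-1}x)\,]\bigr).
  \]
  Each double point \(g0\) has exactly one simple point of \(Z_{x}\) within distance \(2\).  These two
  points determine both \(g\) and \(\iota(g^{-1}x)\), and hence they determine \(x\).  The function
  with divisor \(Z\) given by Theorem~\ref{thm:weierstrass} is therefore separating.
\end{proof}

The Poisson action of \(\Aut(\D)\) has \(\lambda(X) \ge 1/4 \ge \kappa(\D)^{2}/4\) and carries a
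non-constant measurable holomorphic function.  The constant in Theorem~\ref{thm:spectral} is thus
sharp.  Theorem~\ref{thm:classification} suggests a rigidity statement for general K\"ahler groups,
which we leave open.

\begin{question}
  Let \(M\) be a compact K\"ahler manifold with non-amenable fundamental group, and suppose that the
  Bernoulli shift of \(\pi_{1}(M)\) has a non-constant measurable holomorphic function on
  \(\widetilde{M}\).  Must \(\pi_{1}(M)\) be commensurable, up to finite kernels, with a surface group?
\end{question}

\begin{remark}
  Neither simple connectivity nor the K\"ahler condition can be removed from
  Theorem~\ref{thm:main}.  Let \(\Z\) act on \(\C^{n} \setminus \{0\}\) by powers of
  \(z \mapsto 2z\), and let \(F\) be a random holomorphic function with invariant law.  The sequence
  \(\max_{\abs{z} = 2^{k}}\abs{F}\), \(k \in \Z\), is stationary.  It is convex for \(n = 1\) by the
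  three circles theorem, and monotone for \(n \ge 2\) by Hartogs' theorem.  In both cases it is
  constant, so \(F\) is bounded and hence constant, although \(\Z\) does not have property~(T).  For
  \(n = 1\) the space has an invariant K\"ahler metric but is not simply connected.  For \(n \ge 2\)
  it is simply connected, but the quotient is a Hopf manifold and is not K\"ahler.
\end{remark}

\end{document}
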